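\documentclass[aps,pra,onecolumn,floatfix]{revtex4}
\usepackage{amsmath,amssymb,bm}

\begin{document}

\title{Rigorous bounds on the pressure and transition temperature of strongly interacting two-component Fermi gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The superfluid transition of a three-dimensional two-component Fermi gas with divergent scattering length is studied from the microscopic Hamiltonian, with no assumption about the atom pairs. We prove that the pair susceptibility is finite whenever the true pressure lies below the BCS pressure continued to an imaginary gap. Consequently a pair condensate requires $P\lambda^3>4.5\,k_BT$, where $\lambda$ is the thermal wavelength of an atom. We also prove an upper bound on the pressure that holds at every fugacity. Together with scale invariance, these inequalities show that a superfluid unitary gas has $n\lambda^3>2$, so that $T_c\le0.83\,T_F$. The weaker bound $T_c\le1.2\,T_F$ holds uniformly on the BCS side of the resonance. The constants are compared with mean-field theory and with experiment.

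PACS numbers: 03.75.Ss, 05.30.Fk, 05.70.Fh
\end{abstract}

\maketitle

\section{Introduction}

How warm a system of fermions can be while remaining superfluid is a question shared by the physics of superconductors, neutron matter and ultracold atoms. It is hardest at strong coupling, where no expansion parameter is available. An equal mixture of two spin states on a broad Feshbach resonance poses the question in its simplest form. The scattering length $a$ is infinite, the thermodynamics is universal \cite{HO}, and the ratio of the transition temperature $T_c$ to the Fermi temperature $T_F$ is a pure number.

Xiong, Liu and Zhan \cite{XLZ} estimated the transition temperature of the trapped gas from a phenomenological mixture of atoms and dimers, in which the dimers are assigned Fermi statistics. They left a microscopic treatment open. For the uniform gas, mean-field theory gives $T_c\approx0.5\,T_F$ \cite{SRE}. Lattice Monte Carlo calculations extrapolate to $T_c/T_F=0.152(7)$ \cite{BUR} and $0.173(6)$ \cite{GW}, and the measured value is $0.167(13)$ \cite{KU}.

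Much less has been proved. In two dimensions the jump of the superfluid stiffness leads to $T_c\le T_F/8$ \cite{HVR}. That argument does not extend to three dimensions, and $T_c/T_F$ has no model-independent bound \cite{HOF}. Even the stability of the zero-range gas for all particle numbers was established only recently, by Goto \cite{GOTO}. The work closest to ours is the Lee--Yang theorem of Rayudu, Misawa, Zhao and Takahashi \cite{RMZT}: in a pairing field, the partition function of the attractive Hubbard model has only imaginary zeros. This excludes a transition at nonzero field. It does not say when the zeros reach the origin, which is what decides superfluidity. To our knowledge, no explicit upper bound on $T_c/T_F$ has been proved for the three-dimensional unitary gas.

In the present work we control the distance of these zeros from the origin. For the resonant gas with pressure $P$, total density $n$ and thermal wavelength $\lambda=(2\pi\hbar^2/mk_BT)^{1/2}$, we find that a pair condensate requires
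\begin{equation}
\frac{P\lambda^3}{k_BT}>4.5,\qquad n\lambda^3>2,\qquad\text{and hence}\quad T<0.83\,T_F .
\label{main}
\end{equation}

In Sec.~II we derive an inequality between the pressure and the pair susceptibility, valid at every coupling and in every finite box. In Sec.~III we evaluate it in the zero-range limit and obtain the minimum pressure of a superfluid. In Sec.~IV we bound the pressure from above. In Sec.~V the two bounds are combined, through the entropy, into a bound on the transition temperature, which is then compared with experiment. Section~VI contains a summary and discussion.

\section{Two-component Fermi gases in an imaginary pairing field}

We set $\hbar=2m=k_B=1$, so that $\lambda=(4\pi/T)^{1/2}$ and $T_F=(3\pi^2n)^{2/3}$, and write $\beta=1/T$, $z=e^{\beta\mu}$. As in Refs.~\cite{BUR,GOTO}, the contact interaction is defined on a cubic lattice whose spacing $b$ is sent to zero. In a periodic box of volume $V$, with a pairing field $h$, the Hamiltonian is
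\begin{equation}
H(h)=\sum_{\bm k,\sigma}\xi_{\bm k}n_{\bm k\sigma}-U\sum_xB_x^\dagger B_x-h\sum_x(B_x+B_x^\dagger),
\qquad B_x=c_{x\downarrow}c_{x\uparrow}.
\end{equation}
Here $\xi_{\bm k}=\varepsilon_{\bm k}-\mu$ and $\varepsilon_{\bm k}=4b^{-2}\sum_{i=1}^3\sin^2(k_ib/2)$. The coupling $U=g/b^3$ is fixed by
\begin{equation}
\frac1g=\int_{\rm BZ}\frac{d^3k}{(2\pi)^3}\frac1{2\varepsilon_{\bm k}}-\frac1{8\pi a},
\qquad \frac1a\le0 .
\label{ren}
\end{equation}
The present section holds for every $g>0$.

Let $Z(h)={\rm Tr}\,e^{-\beta H(h)}$, which is even in $h$ by gauge symmetry. The pressure $P$ and the pair susceptibility $\chi>0$ are defined by
\begin{equation}
(\beta V)^{-1}\ln Z(h)=P+\chi h^2+O(h^4).
\end{equation}
We call the gas \emph{normal} if $\chi$ stays bounded as $V\to\infty$, and \emph{ordered} otherwise.

A normal gas has no pair condensate. Indeed, put $O=\sum_x(B_x+B_x^\dagger)$. The spectral representation and $x\coth x\le1+x^2/3$ give the standard estimate $\langle O^2\rangle\le2TV\chi+\frac{\beta}{12}\langle[O,[H,O]]\rangle$. For bounded $\chi$ the right side is of order $V$, whereas off-diagonal long-range order of the pairs makes $\langle O^2\rangle$ of order $V^2$.

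We first need a form of the Lee--Yang theorem of Ref.~\cite{RMZT} with one marked space-time point, and we include its short proof. Divide $[0,\beta]$ into $M$ steps of length $\tau$, and use the normal-ordered step ${:}e^{-\tau H}{:}=1-\tau H+O(\tau^2)$. In the resulting Grassmann integral, the free action is $\sum_\sigma\bar\psi_\sigma D\psi_\sigma$. The matrix $D$ is real and is the same for both spins. At each space-time point $i$, replace the field $\tau h$ by independent sources $u_i$ for $\psi_{i\downarrow}\psi_{i\uparrow}$ and $w_i$ for $\bar\psi_{i\uparrow}\bar\psi_{i\downarrow}$. The interaction is generated by derivatives in these sources, so the integral equals
\begin{equation}
\mathcal Z=\prod_i\left(1+\tau U\,\partial_{u_i}\partial_{w_i}\right)
\det\begin{pmatrix}{\rm diag}\,u&D^{\sf T}\\-D&{\rm diag}\,w\end{pmatrix}.
\label{poly}
\end{equation}
Suppose that all $u_i,w_i$ have positive real parts. The matrix then has a positive definite Hermitian part, so its determinant does not vanish.

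Each differential operator in Eq.~(\ref{poly}) preserves this absence of zeros. This is a special case of a lemma of Lieb and Sokal \cite{LS}. To see it, fix the other variables and let $q=c_0+c_1u+c_2w+c_3uw$ be nonzero for ${\rm Re}\,u,{\rm Re}\,w>0$. If $c_3=0$, the operator does nothing. Otherwise $\partial_wq=\lim_{w\to+\infty}q/w$ is nonzero for ${\rm Re}\,u>0$, by Hurwitz's theorem. Thus $q/\partial_wq=w-w_0(u)$ and $\partial_wq/c_3=u-u_0$, with ${\rm Re}\,w_0\le0$ and ${\rm Re}\,u_0\le0$. The ratio $q/c_3$ is therefore a product of two numbers with positive real parts, and it cannot equal $-\tau U$.

Now put $u_i=w_i=\tau h$ everywhere except at one point, where $u_i=w_i=\tau h+y$. As $M\to\infty$, $\mathcal Z$ converges locally uniformly to
\begin{equation}
{\rm Tr}\left\{\left[1+y(B_x+B_x^\dagger)+y^2B_x^\dagger B_x\right]e^{-\beta H(h)}\right\}.
\label{marked}
\end{equation}
By Hurwitz's theorem, this function has no zero with ${\rm Re}\,h>0$ and ${\rm Re}\,y>0$. We apply the same theorem to two further limits.

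The limit $y\to0$ shows that the even function $Z(h)$ has only imaginary zeros $\pm is_j$, with $0<s_1\le s_2\le\cdots$. Since $Z$ is entire of exponential type, Hadamard's theorem gives
\begin{equation}
Z(h)=Z(0)\prod_j\left(1+\frac{h^2}{s_j^2}\right),\qquad \chi=\frac1{\beta V}\sum_j\frac1{s_j^2}.
\end{equation}
Zeros exist because $\chi>0$. For $0\le s<s_1$ we can therefore define the real function
\begin{equation}
\mathcal P(g,s)=\frac{\ln Z(is)}{\beta V}=P+\frac1{\beta V}\sum_j\ln\left(1-\frac{s^2}{s_j^2}\right)\le P-\chi s^2 .
\label{imag}
\end{equation}
It is strictly concave in $s$, and its slope falls from $0$ to $-\infty$ as $s$ increases to $s_1$.

The second limit is $h\to is$. Divide Eq.~(\ref{marked}) by $Z(is)$, put $y=i\zeta/b^3$, and use translation invariance. The result is the polynomial $1+\zeta\,\partial_s\mathcal P-\zeta^2\partial_g\mathcal P$. It has real coefficients and no zero with ${\rm Im}\,\zeta<0$. Its discriminant is therefore nonnegative:
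\begin{equation}
\partial_g\mathcal P+\tfrac14(\partial_s\mathcal P)^2\ge0 .
\label{HJ}
\end{equation}
This is a Rayleigh inequality of the kind known for stable polynomials \cite{BRA}. Two-variable restrictions of such polynomials also appear in recent work on the half-filled Hubbard model \cite{NEEL}.

The main step is to integrate Eq.~(\ref{HJ}) in the coupling at fixed slope. For a constant $\gamma>0$ let
\begin{equation}
\Phi(g)=\max_{0\le s<s_1(g)}\left[\mathcal P(g,s)+2\gamma s\right].
\end{equation}
The maximum is attained at the unique point where $\partial_s\mathcal P=-2\gamma$. Since $\partial_s^2\mathcal P<0$, the implicit function theorem continues this point smoothly in $g$. The continued point stays below $s_1$, because positivity of $Z(is)$ on a compact interval persists under a small change of $g$. Hence $\Phi$ is differentiable, and Eq.~(\ref{HJ}) gives $\Phi'(g)=\partial_g\mathcal P\ge-\gamma^2$. It follows that
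\begin{equation}
\Phi(g)\ge\Phi(0)-g\gamma^2 .
\label{flow}
\end{equation}
Holding a logarithmic derivative fixed to stay away from the zeros is the idea of the barrier method \cite{MSS}. The Legendre transform plays a role similar to that of Gurvits's capacity \cite{GUR}.

At $g=0$ a Bogoliubov transformation gives, with $\omega_j=(2j+1)\pi T$,
\begin{equation}
\mathcal P(0,\delta)=P_0+\frac{2T}V\sum_{\bm k}\sum_{j\ge0}\ln\left(1-\frac{\delta^2}{\omega_j^2+\xi_{\bm k}^2}\right),
\label{free}
\end{equation}
where $P_0$ is the ideal-gas pressure. In particular $s_1(0)\ge\pi T$, so $\Phi(0)\ge\mathcal P(0,\delta)+2\gamma\delta$ for $0<\delta<\pi T$. On the other hand, Eq.~(\ref{imag}) gives $\Phi(g)\le P+\gamma^2/\chi$. Choosing $\gamma=\delta/g$ in Eq.~(\ref{flow}), we arrive at
\begin{equation}
P+\frac{\delta^2}{g^2\chi}\ \ge\ P_\delta\equiv\mathcal P(0,\delta)+\frac{\delta^2}g,
\qquad 0<\delta<\pi T .
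\label{crit}
\end{equation}
The quantity $P_\delta$ is exactly the BCS pressure at the imaginary gap $\Delta=i\delta$.

If $P<P_\delta$, Eq.~(\ref{crit}) gives $g^2\chi\le\delta^2/(P_\delta-P)$. The bound $\Phi(g)\le P+2\gamma s_1$ likewise gives a gap in the zeros, $s_1\ge g(P_\delta-P)/2\delta$. The volume and the cutoff enter the bound on $g^2\chi$ only through the two pressures, and $g^2\chi$ is the susceptibility of the renormalized pair field $gB_x/b^3$. In the thermodynamic limit, which is understood from now on unless $V$ appears, we conclude:

\emph{An ordered gas satisfies $P\ge P_\delta$ for every $0<\delta<\pi T$.}

\section{Minimum pressure for the emergence of a pair condensate}

Let $p=P\lambda^3/T$ and $p_0=P_0\lambda^3/T$. We choose the energy unit so that $T=1$, and take $\delta^2=3$ throughout. By Eqs.~(\ref{ren}), (\ref{free}) and (\ref{crit}), an ordered gas with $1/a\le0$ obeys $p\ge p_0+v$, where
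\begin{equation}
v(\mu)=\lambda^3\int_{\rm BZ}\frac{d^3k}{(2\pi)^3}
\left[2\sum_{j\ge0}\ln\left(1-\frac3{\omega_j^2+\xi_{\bm k}^2}\right)+\frac3{2\varepsilon_{\bm k}}\right].
\label{vlat}
\end{equation}
We also have $p\ge p_0$, because $P$ increases with $g$.

The bracket in Eq.~(\ref{vlat}) is $O(\varepsilon^{-2})$ at large $\varepsilon$, and $4k^2/\pi^2\le\varepsilon_{\bm k}\le k^2$. By dominated convergence, $v$ and $p_0$ have limits as $b\to0$, locally uniformly in $\mu$. In these limits the measure becomes $(2/\sqrt\pi)\sqrt\varepsilon\,d\varepsilon$, and $p_0=-2\,{\rm Li}_{5/2}(-e^\mu)$. We estimate the limiting functions first.

Write the logarithm as $-\int_0^3dt/(\omega_j^2-t+\xi^2)$, and use
\begin{equation}
\frac1{2\varepsilon}=\sum_{j\ge0}\frac2{\omega_j^2+\varepsilon^2}+\frac1{\varepsilon(e^\varepsilon+1)},\qquad
\int_0^\infty\frac{\sqrt\varepsilon\,d\varepsilon}{(\varepsilon-\mu)^2+\Omega^2}=\frac{\pi}{\sqrt{2\Omega}}\,\Theta\!\left(\frac\mu\Omega\right),
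\end{equation}
where $\Theta(x)=(x+\sqrt{1+x^2})^{1/2}$. With $\Omega_j=(\omega_j^2-t)^{1/2}$, this gives
\begin{equation}
v(\mu)=6(1-\sqrt2)\zeta(\tfrac12)-2\sqrt{2\pi}\sum_{j\ge0}I_j,\qquad
I_j=\int_0^3dt\left[\frac{\Theta(\mu/\Omega_j)}{\Omega_j^{1/2}}-\frac1{\omega_j^{1/2}}\right].
\label{vsum}
\end{equation}
Here $\zeta$ is the Riemann zeta function, and the first term equals $3.629392$.

The function $\Theta$ is increasing, and $\Theta''=\Theta\,(\rho-2x)/4\rho^3$ with $\rho=\sqrt{1+x^2}$. It is thus convex for $x\le1/\sqrt3$. Since $\Omega_j^2\ge\pi^2-3>27/4$, the function $v$ is decreasing and \emph{concave for $\mu\le3/2$}. It lies above its chords there, so four values of $v$ will suffice.

The first term of the series is elementary:
\begin{equation}
I_0=\frac43\Big[(r+2\mu)\sqrt{r-\mu}\,\Big]_{r=\sqrt{\mu^2+\pi^2-3}}^{r=\sqrt{\mu^2+\pi^2}}-\frac3{\sqrt\pi}.
\label{I0}
\end{equation}
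For the remaining terms we use $\Theta''\le1/3$ for $x\ge-1/6$. For $x\ge0$ this follows from $\Theta(\rho-x)=1/\Theta\le1$, and for $x\le0$ from $\Theta\le1$. Hence $\Theta\le1+x/2+x^2/6$ in this range.

For $j\ge1$ we have $\Omega_j>9$, and $0\le\Omega_j^{-\nu}-\omega_j^{-\nu}\le\frac12\nu t\,\Omega_j^{-\nu-2}$ for $\nu>0$. When $\mu\ge-1$, the integrand of $I_j$ is therefore at most
\[
\frac\mu2\,\omega_j^{-3/2}+\left(\frac t4+\frac{|\mu|t}{24}+\frac{\mu^2}6\right)\Omega_j^{-5/2}.
\]
We sum this using $\Omega_j^2\ge\omega_j^2[1-1/(3\pi^2)]$ and $\sum_{j\ge1}\omega_j^{-\nu}=\pi^{-\nu}[(1-2^{-\nu})\zeta(\nu)-1]$. The result is
\begin{equation}
\sum_{j\ge1}I_j\le0.185539\,\mu+0.00623\left(\frac98+\frac{|\mu|}5+\frac{\mu^2}2\right).
\label{tail}
\end{equation}
Substitution into Eqs.~(\ref{vsum})--(\ref{tail}) gives the following values.
\begin{center}
\begin{tabular}{c|cccc}
$\mu$ & $-1$ & $0$ & $1$ & $3/2$\\ \hline
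$I_0$ & $\ -0.20259\ $ & $\ 0.07420\ $ & $\ 0.40256\ $ & $\ 0.57623\ $\\
$\sum_{j\ge1}I_j\le$ & $-0.17416$ & $0.00701$ & $0.19691$ & $0.29420$\\
$v\ge$ & $5.518$ & $3.222$ & $0.624$ & $-0.735$
\end{tabular}
\end{center}

The standard Fermi--Dirac integrals give $(p_0,p_0',p_0'')=(1.7344,\,1.5303,\,1.2098)$ at $\mu=0$ and $(4.0045,\,3.1513,\,2.0541)$ at $\mu=1$. Moreover $p_0''$ is positive and increasing. We bound $p_0$ below by Taylor's formula and $v$ by its chords. With $d=\mu-1$,
\begin{equation}
p_0+v\ge\begin{cases}
4.956-0.759\,\mu, & -1\le\mu\le0,\\
4.628+0.554\,d+0.604\,d^2, & 0\le\mu\le1,\\
4.628+0.433\,d+1.027\,d^2, & 1\le\mu\le3/2 .
\end{cases}
\label{pieces}
\end{equation}

The right side of Eq.~(\ref{pieces}) strictly exceeds
\begin{equation}
p_*(\mu)=\max\{4.5,\ \ 3.6+0.95\mu,\ \ 3.3+1.15\mu\}.
\end{equation}
For the first line this is immediate. The second line has minimum $4.628-0.554^2/2.416>4.5009$, and it lies above both linear functions because $d\le0$. The third line exceeds the linear functions by $0.078-0.517d+1.027d^2$ and $0.178-0.717d+1.027d^2$, and both have negative discriminants.

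These strict inequalities on a compact interval persist for small $b$. For $\mu\le-1$, Eq.~(\ref{vlat}) shows directly on the lattice that $v(\mu)\ge v(-1)>5.5$. For $\mu\ge3/2$ we use $p\ge p_0$. The lattice function $p_0$ is convex, and for small $b$ its value and slope at $\mu=3/2$ exceed $5.5$ and $3$. It thus stays above $p_*$. We have proved the following statement.

\emph{There is a number $b_0>0$ such that every ordered gas with $1/a\le0$ and $b<b_0\lambda$ satisfies}
\begin{equation}
\frac{P\lambda^3}T>p_*(\beta\mu)\ge4.5 .
\label{pmin}
\end{equation}

\section{The overall pressure of atoms and pairs}

To turn Eq.~(\ref{pmin}) into a statement about the density, we must exclude a large pressure at a small fugacity. Let $E_{\bm k}=E_{-\bm k}>0$ be any function satisfying
\begin{equation}
\frac gV\sum_{\bm k}\frac1{2E_{\bm k}}\le1 .
\label{cond}
\end{equation}
We shall show that
\begin{equation}
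P\le\frac TV\sum_{\bm k}\ln\left[1+2e^{-\beta\xi_{\bm k}}+e^{-2\beta(\xi_{\bm k}-E_{\bm k})}\right].
\label{upper}
\end{equation}
In this bound single atoms keep their free energies $\xi_{\bm k}$, and the interaction enters only through the pair term, of order $z^2$. For a single site, the choice $E=U/2$ gives equality.

Split $H(0)$ into $\sum(\xi_{\bm k}-E_{\bm k})n_{\bm k\sigma}$ and $\sum E_{\bm k}n_{\bm k\sigma}-U\sum n_{x\uparrow}n_{x\downarrow}$, and apply the Golden--Thompson inequality ${\rm Tr}\,e^{H_1+H_2}\le{\rm Tr}\,e^{H_1}e^{H_2}$ for Hermitian $H_1,H_2$. In the second factor use the Trotter formula with a discrete auxiliary field, as in Ref.~\cite{HIR}:
\[
1+\tau Un_\uparrow n_\downarrow=\mathbb E\,(1+\phi n_\uparrow)(1+\phi n_\downarrow).
\]
Here $\phi=\pm\sqrt{\tau U}$ with equal probabilities, independently at each space-time point. Taking the trace over both spins gives
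\begin{equation}
Z(0)\le\lim_{M\to\infty}\mathbb E\det(1+R)^2,\qquad
R=e^{-\beta(\xi-E)}\prod_{l=1}^M\Big[e^{-\tau E}\prod_x\big(1+\phi_{xl}\,\bm e_x\bm e_x^{\sf T}\big)\Big].
\label{GT}
\end{equation}
The vectors $\bm e_x$ form the site basis, in which all these one-particle matrices are real.

Each random variable enters $R$ through a matrix of rank one. We claim that, as a consequence, for any fixed real rectangular matrices $X,Y$ of the same shape,
\begin{equation}
\mathbb E\det KK^{\sf T}\le\det\mathbb E\,KK^{\sf T},\qquad K=Y+RX .
\label{jensen}
\end{equation}

First consider a single variable, $K=C+\phi\,\bm\alpha\bm\eta^{\sf T}$. An orthogonal change of the columns makes $\bm\eta$ point along the first axis, so that only the first column of $K$ is random. Expand $\det KK^{\sf T}$ by the Cauchy--Binet formula and average. One obtains the sum of the squared maximal minors of the enlarged matrix $(C,\sqrt{\tau U}|\bm\eta|\bm\alpha)$, except for those containing both its first and its last column. Including the missing squares gives $\det(CC^{\sf T}+\tau U|\bm\eta|^2\bm\alpha\bm\alpha^{\sf T})=\det\mathbb E\,KK^{\sf T}$.

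For the general case, remove the factors of $R$ from the right. A fixed factor is absorbed into $X$. If $R=R'(1+\phi\,\bm e_x\bm e_x^{\sf T})$, apply the single-variable result at fixed $R'$, with $\bm\alpha=R'\bm e_x$ and $\bm\eta=X^{\sf T}\bm e_x$. The average of $KK^{\sf T}$ over $\phi$ equals $K'K'^{\sf T}$, where
\[
K'=(Y,\,0)+R'\big(X,\ \sqrt{\tau U}\,|\bm\eta|\,\bm e_x\big).
\]
This has the same form as $K$, with fixed enlarged matrices and one random factor fewer. Equation~(\ref{jensen}) follows by induction.

We take $X=Y=W^{1/2}$ with $W_{\bm k}=1/2E_{\bm k}$. A free resolvent is also the comparison matrix in Goto's ground-state argument \cite{GOTO}. Since $\mathbb ER=e^{-\beta\xi}$, Eq.~(\ref{jensen}) becomes
\begin{equation}
\det W\ \mathbb E\det(1+R)^2\le\det\left[W+2e^{-\beta\xi}W+\mathbb E\,RWR^{\sf T}\right].
\label{detW}
\end{equation}
In the last term, one averaged time step acts on a matrix $G$ diagonal in momentum as
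\[
G_{\bm k}\mapsto e^{-2\tau E_{\bm k}}\Big(G_{\bm k}+\frac{\tau g}V\sum_{\bm q}G_{\bm q}\Big).
\]
This map is monotone. By Eq.~(\ref{cond}), it sends $W_{\bm k}$ to at most $e^{-2\tau E_{\bm k}}(1+2\tau E_{\bm k})W_{\bm k}\le W_{\bm k}$. Hence $\mathbb E\,RWR^{\sf T}$ is diagonal in momentum and is bounded by $e^{-2\beta(\xi-E)}W$. Equations~(\ref{GT}) and (\ref{detW}) now prove Eq.~(\ref{upper}).

For the resonant gas, again with $T=1$, we choose
\begin{equation}
E_{\bm k}=\varepsilon_{\bm k}+\kappa^2-L,\qquad L=\ln(1+\varepsilon_{\bm k}/\kappa^2),\qquad\kappa^2=1.37 .
\end{equation}
This is positive, because $L/(\varepsilon+\kappa^2)\le1/(e\kappa^2)<1$. By Eq.~(\ref{ren}) and dominated convergence, condition (\ref{cond}) holds for small $b$, large $V$ and all $1/a\le0$, provided that $\int_0^\infty(k^2/E-1)\,dk<0$ for $\varepsilon=k^2$.

To check this, put $k=\kappa\tan\theta$, so that $L=-2\ln\cos\theta$. Then
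\begin{equation}
\frac{2\kappa}\pi\int_0^\infty\left(\frac{k^2}E-1\right)dk
=-\kappa^2+\frac2\pi\int_0^{\pi/2}\frac{L\sin^2\theta\,d\theta}{1-\kappa^{-2}L\cos^2\theta}
\le-\kappa^2-J'(0)+\frac{J''(1)}{\kappa^2-e^{-1}},
\label{check}
\end{equation}
where
\[
J(\nu)=\frac2\pi\int_0^{\pi/2}\sin^2\theta\,\cos^{2\nu}\theta\,d\theta=\frac{\Gamma(\nu+\frac12)}{2\sqrt\pi\,\Gamma(\nu+2)} .
\]
Differentiation gives
\[
-J'(0)=\tfrac12+\ln2<1.194,\qquad
J''(1)=\tfrac18\left[(2\ln2-\tfrac12)^2+\tfrac{\pi^2}3-\tfrac{11}4\right]<0.166 .
\]
The right side of Eq.~(\ref{check}) is therefore below $-0.01$, as required.

Finally we use $\ln(1+x)\le x$ in Eq.~(\ref{upper}), together with $\int d^3k\,(2\pi)^{-3}(1+k^2/\kappa^2)^{-2}=\kappa^3/8\pi$. For all $z>0$ and $1/a\le0$, we obtain
\begin{equation}
p\le A_1z+A_2z^2,\qquad A_1\to2,\quad A_2\to\sqrt\pi\,\kappa^3e^{2\kappa^2}<44.1\quad(b/\lambda\to0).
\label{pmax}
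\end{equation}
The coefficients depend only on $b/\lambda$. In particular, for small $b/\lambda$,
\begin{equation}
p\le0.65\quad\text{at }z=\tfrac1{10},\qquad p\le0.152\quad\text{at }z=\tfrac1{25}.
\label{two}
\end{equation}

\section{Entropy and transition temperature}

Consider an ordered gas at $T=1$ with chemical potential $\mu$ and density $n$. If phases coexist, $n$ may be any number between the one-sided derivatives of $P$ in $\mu$. Convexity of $P$ in $\mu$, with Eqs.~(\ref{pmin}) and (\ref{two}), gives
\begin{equation}
n\lambda^3(\mu+\ln10)\ge p-0.65>\max\{3.85,\ 1.15(\mu+\ln10)\}.
\end{equation}
The first entry shows that $\mu+\ln10>0$, and the second then gives $n\lambda^3>1.15$. Since $n\lambda^3=(8/3\sqrt\pi)(T_F/T)^{3/2}$, we find
\begin{equation}
T<1.2\,T_F
\label{uniform}
\end{equation}
for every ordered gas with $1/a\le0$ and sufficiently small $b/\lambda$.

On resonance the bound can be improved, because scale invariance determines the entropy. We derive the relation we need from the lattice model, so that universality does not have to be assumed.

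Let $F_b(n,T)=\sup_\mu[\mu n-P]$ be the free-energy density. It is convex in $n$ and concave in $T$. Let $S=-\partial_T^+F_b$ be the entropy density, where $+$ denotes a right derivative. At $1/a=0$, Eq.~(\ref{ren}) makes $g$ proportional to $b$, so that
\begin{equation}
F_{\ell b}(n,T)=\ell^{-5}F_b(\ell^3n,\ell^2T).
\end{equation}
A finite convex--concave function on an open rectangle is continuous. Its one-sided directional derivative exists and is the sum of the two partial directional derivatives (Theorems 35.1 and 35.6 of Ref.~\cite{ROC}). Using $\partial_n^+F_b\ge\mu$ and $F_b=\mu n-P$, we therefore have
\begin{equation}
b\,\partial_b^+F_b=-5F_b+3n\,\partial_n^+F_b-2TS\ge5P-2\mu n-2TS .
\end{equation}

At fixed $n$ and $T$, Eq.~(\ref{pmax}) bounds $F_b$ from below uniformly for small $b$. The quantity $b\,\partial_b^+F_b$ thus cannot stay above a positive constant as $b\to0$, since that would force $F_b\to-\infty$. Hence there is a sequence $b\to0$ along which
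\begin{equation}
TS\ge\tfrac52P-\mu n-o(1).
\label{entropy}
\end{equation}
This is one half of the familiar universal relation \cite{HO}.

For any $\mu'$ and any $T'>T$, concavity in the temperature gives
\begin{equation}
P(\mu',T')\ge\mu'n-F_b(n,T')\ge P+n(\mu'-\mu)+S(T'-T).
\label{plane}
\end{equation}
Take $T=1$, $T'=4$ and $\mu'=-4\ln25$. By Eq.~(\ref{two}), $\lambda^3P(\mu',T')\le32\times0.152$, where $\lambda$ still refers to $T=1$. Equations~(\ref{entropy}) and (\ref{plane}) then yield
\begin{equation}
n\lambda^3(\mu+\ln25)\ge\tfrac{17}8\,p-1.216-o(1).
\label{last}
\end{equation}

Suppose that the gas is ordered, so that Eq.~(\ref{pmin}) applies. For $\mu\le0.9$ use $p>4.5$, and for $\mu\ge0.9$ use $p>3.6+0.95\mu$. In both cases
\[
\tfrac{17}8\,p-1.216>\max\{8.3,\ 2(\mu+\ln25)+0.01\}.
\]
Far enough along the sequence, Eq.~(\ref{last}) therefore forces $n\lambda^3>2$. We have reached the final result.

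\emph{If the resonant gas at density $n$ and temperature $T$ is ordered in the zero-range limit, that is, for all sufficiently small $b$, then}
\begin{equation}
n\lambda^3>2,\qquad \frac T{T_F}<\left(\frac4{3\sqrt\pi}\right)^{2/3}<0.83 .
\label{final}
\end{equation}
Each spin state must thus have more than one atom per cubic thermal wavelength. This completes the proof of Eq.~(\ref{main}).

We now compare these bounds with known values. At fixed pressure the transition temperature is proportional to $p_c^{-2/5}$, where $p_c$ is the critical value of $P\lambda^3/T$.

An ideal Bose gas of dimers of mass $2m$ condenses at $p_c=2^{3/2}\zeta(5/2)=3.79$. Equation~(\ref{pmin}) therefore proves that, at equal pressure, the unitary gas is still normal at the temperature where the ideal dimer gas condenses. Mean-field theory places the transition at $\beta\mu\approx1.5$ \cite{SRE}, where $p_0\approx5.9$. At fixed pressure, our rigorous upper limit on the temperature is only about $11\%$ above this mean-field value.

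In the experiment of Ku \textit{et al.} \cite{KU}, the transition occurs at $T\approx0.167\,T_F$ and $P\approx0.55\times\frac25nT_F$, which corresponds to $p_c\approx29$. Our limit exceeds the measured temperature by a factor of about two at fixed pressure, and of about five at fixed density.

The estimate of Ref.~\cite{XLZ}, about $0.21\,T_F^{\rm trap}$, refers to a harmonic trap, for which $T_F^{\rm trap}=(3N)^{1/3}\omega_{ho}$. A comparison is possible within the local density approximation used there. For $z\le1/3$, Eq.~(\ref{pmax}) and $p_0\ge2z-2^{-3/2}z^2$ give $p-p_0<5$ in the zero-range limit, whereas order requires $p-p_0\ge v>5.5$. A condensate in the trap therefore needs a central fugacity $z_0>1/3$. With $p\ge p_0$, the atom number satisfies
\[
N=\Big(\frac T{\omega_{ho}}\Big)^3\int_0^\infty\frac{p(\ln z_0-x)}{\sqrt{\pi x}}\,dx\ \ge\ -2\,{\rm Li}_3(-\tfrac13)\Big(\frac T{\omega_{ho}}\Big)^3 .
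\]
This gives $T<0.81\,T_F^{\rm trap}$ in that approximation.

\section{Summary and Discussion}

We have obtained explicit necessary conditions for pair condensation in a Fermi gas with divergent scattering length. They follow from the Hamiltonian, with no model of the dimers and no truncated expansion. The central result is Eq.~(\ref{crit}): the pair susceptibility cannot diverge until the pressure reaches the BCS pressure at imaginary gap. Combined with the upper bound (\ref{upper}), it gives $T_c\le0.83\,T_F$ on resonance and $T_c\le1.2\,T_F$ for all negative scattering lengths.

These results are one-sided. We have not proved that the unitary gas becomes superfluid at low temperature, and the bounds do not replace experiment or simulation as determinations of $T_c$.

Part of the remaining gap lies in the passage from pressure to density. The coefficient of $z^2$ in Eq.~(\ref{pmax}) is about $44$, while the exact virial coefficient is $3\sqrt2/4\approx1.06$. A sharper upper bound on the pressure could be inserted in Sec.~V with no change to Sec.~II. Moreover, Eq.~(\ref{crit}) holds at every coupling and filling of the lattice model. It thus converts upper bounds on the pressure into proofs of normal behavior on the BEC side of the resonance and in optical lattices as well.

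\end{document}
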